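\documentclass[11pt]{amsart}
\usepackage[left=32mm,right=32mm,top=30mm,bottom=32mm]{geometry}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Det}{Det}

\numberwithin{equation}{section}

\title[Length products of optimal order]{The optimal order in Minkowski's second principle for Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

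\begin{abstract}
By Minkowski's second theorem, a flat $n$-torus of unit volume has a homology basis of closed geodesics with length product at most $2^n/b_n$, where $b_n$ is the volume of the Euclidean unit ball. We prove this for every Riemannian torus, with $2$ replaced by a number which is at most $8$ and tends to $4$. The best constant therefore has order $n^{n/2}$ up to an exponential factor, whereas the previous upper bound was $n!$. The inequality holds for any $n$ classes of degree one with non-zero cup product modulo $2$, and in this generality $4$ cannot be lowered below $\pi$. We also obtain a product inequality for cohomology classes of arbitrary degrees, which applies to all closed manifolds and carries Minkowski's own constant. The proofs rest on a Morse-theoretic property of the entropy of probability measures.
\end{abstract}

\maketitle

\section{Introduction}

The successive minima $\lambda_1\le\dots\le\lambda_n$ of a symmetric convex body $K\subset\R^n$ are the dilation factors at which $K$ first contains $1,\dots,n$ independent integer vectors. Minkowski's second theorem states that $\lambda_1\cdots\lambda_n\cdot\vol(K)\le 2^n$. Balacheff, Karam and Parlier \cite{BKP} read it as a statement on closed geodesics: on a flat reversible Finsler $n$-torus with Busemann--Hausdorff volume $V$, some closed geodesics $\gamma_1,\dots,\gamma_n$ form a basis of the real homology and satisfy
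\begin{equation}\label{eq:mink}
\prod_{k=1}^n\ell(\gamma_k)\le\frac{2^n}{b_n}\cdot V .
\end{equation}
Here $b_n$ is the volume of the Euclidean unit ball, so that $b_n^{-1/n}\sim\sqrt{n/2\pi e}$. They asked what remains of \eqref{eq:mink} when the metric is not flat, and recorded the best constant as an open problem.

\medskip

For Riemannian tori, the existence of a constant was a question of Gromov \cite{Gro96}. Balacheff and Karam \cite{BK16} answered it with the constant $n^n$, building on Guth's use of minimal hypersurfaces \cite{Gut10}. The best bound known to us is $n!$. It is due to Avvakumov, Balitskiy, Hubard and Karasev \cite[Theorem 1.18]{ABHK}, who use the separating sets of Papasoglu and Nabutovsky \cite{Pap20,Nab22}. Up to exponential factors, both constants are the \emph{square} of Minkowski's. Our first result shows that the flat order of magnitude is the true one. Manifolds are closed and connected unless we say otherwise.

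\begin{theorem}\label{th:tori}
There are numbers $c_n\le 8$, with $c_n\to4$ as $n\to\infty$, for which the following holds. On every Riemannian torus $T$ of dimension $n$, some closed geodesics $\gamma_1,\dots,\gamma_n$ form a $\Z_2$-homology basis, hence an $\R$-homology basis, and satisfy
$$
\prod_{k=1}^n\ell(\gamma_k)\le\frac{c_n^{\,n}}{b_n}\cdot\vol(T).
$$
\end{theorem}

Some flat tori require a constant at least $1/b_n$. Thus the logarithm of the best constant is $\frac n2\log n+O(n)$. In low dimensions the bound $n!$ remains the better one.

\medskip

Theorem \ref{th:tori} comes from an inequality for cup products. Following \cite{BK16}, for a non-zero class $\alpha\in H^1(M;\Z_2)$ we write $L(\alpha)$ for the least length of a loop on which $\alpha$ does not vanish.

\begin{theorem}\label{th:cup}
Let $M$ be a Riemannian manifold of dimension $n$, and let $\alpha_1,\dots,\alpha_n$ be classes in $H^1(M;\Z_2)$, not necessarily distinct, with $\alpha_1\cup\dots\cup\alpha_n\neq0$. Then
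$$
\prod_{k=1}^nL(\alpha_k)\le\frac{c_n^{\,n}}{b_n}\cdot\vol(M).
$$
No sequence for which this holds has a lower limit smaller than $\pi$.
\end{theorem}

Replacing each $L(\alpha_k)$ by the systole leaves a systolic inequality with a constant of order $\sqrt n$, which is the order suggested by the round projective space (compare \cite{Nab22}). There is no formal way back from the systole to the product. In a lattice one can equalize the successive minima by passing to multiples of the short vectors. For a general metric, a high multiple of a homology class need not be any longer than the class itself.

The main theorem of \cite{BKP} concerns the form $F_M(\beta_1,\dots,\beta_n)=\beta_1\cup\dots\cup\beta_n[M]$ on $H^1(M;\Z_2)$ and its hyperdeterminant modulo $2$. We can replace the factor $n^b$ in that theorem by $O(\sqrt n)^b$.

\begin{corollary}\label{cor:det}
Let $M$ be a Riemannian manifold of dimension $n$, with first $\Z_2$-Betti number $b>0$ and $\Det_2F_M\neq0$. Then some closed geodesics $\gamma_1,\dots,\gamma_b$ form a $\Z_2$-homology basis and satisfy
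$$
\prod_{k=1}^b\ell(\gamma_k)\le c_n^{\,b}\cdot\left(\frac{\vol(M)}{b_n}\right)^{b/n}.
$$
\end{corollary}

\medskip

We next turn to classes of higher degree. Here one cannot simply replace lengths of loops by volumes of cycles, because of systolic freedom \cite{Gro96,Fre99}. We use another measurement. Embed $M$ in $L^\infty(M)$ by $\iota(x)=d(x,\cdot)$, and let $U_r$ be the open $r$-neighborhood of the image. The \emph{radius} of a non-zero cohomology class $\alpha$ of positive degree is
$$
\rho(\alpha):=\sup\{r>0\mid\alpha\text{ is the restriction of a class on }U_r\}.
$$
In top degree this is Gromov's filling radius \cite{Gro83}. Every manifold then satisfies a form of Minkowski's second theorem, with the constant of \eqref{eq:mink}.

\begin{theorem}\label{th:radii}
Let $M$ be a Riemannian manifold of dimension $n$. Let $\alpha_1,\dots,\alpha_m$ be cohomology classes over a field, of positive degrees $d_1,\dots,d_m$ with sum $n$, whose cup product is non-zero. Then
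$$
\prod_{i=1}^m\rho(\alpha_i)^{d_i}\le\frac{2^n}{b_n}\cdot\vol(M).
$$
\end{theorem}

The round spheres show that $2$ cannot be replaced by a number below $\pi/4$. The theorem yields length products for non-abelian fundamental groups.

\begin{corollary}\label{cor:groups}
In Theorem \ref{th:radii}, suppose that each $\alpha_i$ is pulled back from the cohomology of a group $\Gamma_i$ by a homomorphism $\pi_1M\to\Gamma_i$. Let $\gamma_i$ be a shortest loop with non-trivial image in $\Gamma_i$. Then
$$
\prod_{i=1}^m\ell(\gamma_i)^{d_i}\le\frac{12^n}{b_n}\cdot\vol(M).
$$
\end{corollary}

This applies, for instance, to an arbitrary metric on a product of aspherical manifolds, with $\Gamma_i$ the fundamental group of the $i$-th factor.

There is also a combinatorial version, in which $L(\alpha)$ counts edges. It should be compared with the vertex bounds of \cite{ABHK}, where the constant is again of order $n!$.

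\begin{theorem}\label{th:complex}
Let $X$ be a connected simplicial complex with $N$ vertices, and let $\alpha_1,\dots,\alpha_n\in H^1(X;\Z_2)$ have non-zero cup product. Then
$$
\prod_{k=1}^nL(\alpha_k)\le(4\sqrt n)^n\cdot N .
$$
\end{theorem}

\medskip

Two questions are left open. We do not obtain the exact inequality \eqref{eq:mink} for Riemannian tori. For Finsler tori we reach the optimal order only when the tangent norms have bounded volume ratio (Corollary \ref{cor:finsler}). We expect this restriction to be unnecessary.

\begin{conjecture}
There is a constant $C$ such that, for all $n$, inequality \eqref{eq:mink} holds on every reversible Finsler $n$-torus once $2$ is replaced by $C$.
\end{conjecture}

\medskip

Here is the idea of the proofs. We replace each point of $M$ by a small Gaussian measure, so that the fundamental class becomes a cycle in a space of probability measures. In $\R^j$, a Gaussian with standard deviation $s$ has entropy $j\log s$ plus a constant. Proposition \ref{prop:growth} says that this rate of growth is available to every $j$-dimensional cycle of measures, on every finite metric space. We let the measures spread until they reach the scale of the shortest class. We then take the cap product with that class, and continue with a cycle of one dimension less. Each class contributes the logarithm of its own length to the entropy, and the entropy cannot exceed the logarithm of the volume.

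Several ingredients have a history. Mapping a manifold to a space of measures goes back to Gromov's smoothing technique \cite{Gro82} and to Besson, Courtois and Gallot \cite{BCG95}. The joint control of entropy and variance is modeled on the behavior of heat kernels along a Ricci flow \cite{Per02,Bam20}. The maximal variance of a Lipschitz function is the spread constant of \cite{ABS98}, and the mean distance is used to filter spaces of measures in \cite{AMMW}. Deducing the vanishing of homology from partial traces of a Hessian is the method of Andreotti and Frankel \cite{AF59}, in the form given to it by Sha and Wu \cite{Sha86,Wu87}.

\medskip

Section \ref{sec:entropy} establishes the entropy growth. Section \ref{sec:manifolds} applies it to length products on manifolds, and Section \ref{sec:beyond} treats higher degrees and simplicial complexes.

\section{Entropy growth along cycles of measures}\label{sec:entropy}

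In this section we fix an integer $n\ge1$ and a real number $\kappa\ge0$. We will take $\kappa=0$ in every application except that of Section \ref{sec:complex}. Homology has arbitrary coefficients.

\subsection{Entropy and spread}

A \emph{weighted space} is a finite metric space $(Y,d)$ with a positive weight $v_y$ at each point. We write $v(Y)$ for the total weight. Let a finite group $G$, possibly trivial, act on $Y$ by isometries that preserve the weights. The simplex of probability measures on $Y$ is denoted by $\cP=\cP(Y)$, and its interior by $\cP^\circ$. For $p\in\cP$ put
$$
\Ent(p):=\sum_yp_y\log\frac{v_y}{p_y},\qquad
S(p):=\max_\varphi\sqrt{\Var_p\varphi},\qquad
D(p):=\sum_{y,z}p_yp_z\,d(y,z),
$$
where $\varphi$ runs over the $1$-Lipschitz functions on $Y$. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\Ent(p)\le\log v(Y).
\end{equation}
The \emph{spread} of $p$ is
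$$
\sigma(p):=\max\left\{S(p),\ \frac{D(p)+\kappa}{2\sqrt n}\right\}.
$$
These functions are continuous and $G$-invariant. We work with the open sets
$$
\cQ(s):=\{p\in\cP\mid\sigma(p)<s\},\qquad\cQ(s,h):=\{p\in\cQ(s)\mid\Ent(p)>h\}.
$$

A tangent vector at $p\in\cP^\circ$ can be written as $fp$, where $f$ is a function on $Y$ with mean zero for $p$. We give it the norm of $f$ in $L^2(p)$; this is the Fisher metric. For a smooth function $F$ on $\cP^\circ$, let $F''$ be the quadratic form given by the second derivative of $F$ along \emph{straight lines}. If $\Pi$ is a subspace of the tangent space, $\tr_\Pi F''$ denotes the trace of $F''$ on $\Pi$ with respect to the Fisher metric.

\begin{lemma}\label{lem:traces}
Let $\Pi$ be a tangent subspace of dimension $j$ at a point of $\cP^\circ$, and let $\varphi$ be $1$-Lipschitz. Then
$$
\tr_\Pi\Ent''=-j,\qquad\tr_\Pi(\Var\varphi)''\ge-2S^2,\qquad\tr_\Pi D''\ge-2\sqrt j\,S .
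$$
\end{lemma}

\begin{proof}
Write $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2(p)$. In the direction $fp$, the three second derivatives are
$$
-\langle f,f\rangle,\qquad-2\langle\varphi,f\rangle^2,\qquad2\sum_zp_zf(z)\,\langle d(\cdot,z),f\rangle .
$$
The first claim follows. Let $f_1,\dots,f_j$ be an orthonormal basis of $\Pi$. These functions have mean zero, so Bessel's inequality gives $\sum_i\langle\varphi,f_i\rangle^2\le\Var_p\varphi\le S^2$. This is the second claim. The same bound applies to each $1$-Lipschitz function $d(\cdot,z)$. Using the Cauchy--Schwarz inequality twice, we get
$$
|\tr_\Pi D''|\le2S\sum_zp_z\Big(\sum_if_i(z)^2\Big)^{1/2}\le2S\Big(\sum_i\langle f_i,f_i\rangle\Big)^{1/2}=2\sqrt j\,S.\qedhere
$$
\end{proof}

We need smooth substitutes for $\Ent$ and $\sigma^2$. The $1$-Lipschitz functions modulo constants form a compact convex polytope, and $\Var_p\varphi$ is convex in $\varphi$. Hence $\sigma^2$ is the maximum of a finite $G$-invariant list of non-negative polynomials $F_1,\dots,F_J$. The list consists of $(D+\kappa)^2/4n$ and of the functions $\Var\varphi$ for the vertices $\varphi$ of the polytope. Given $\eps>0$, define on $\cP^\circ$
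$$
E:=\Ent+\eps\sum_y\log p_y,\qquad\Sigma:=\eps\log\sum_{i=1}^Je^{F_i/\eps}.
$$
These functions are smooth and invariant. They satisfy
\begin{equation}\label{eq:approx}
E\le\Ent,\qquad\sigma^2\le\Sigma\le\sigma^2+\eps\log J,\qquad\Sigma\ge\eps\log2,
\end{equation}
and $E$ tends to $-\infty$ at the boundary of the simplex.

\begin{lemma}\label{lem:smooth}
For every tangent subspace $\Pi$ of dimension $j\le n$,
$$
\tr_\Pi E''\le-j\qquad\text{and}\qquad\tr_\Pi\Sigma''\ge-2\Sigma .
$$
\end{lemma}

\begin{proof}
The first inequality holds because $E-\Ent$ is concave. For the second, we check that $\tr_\Pi F_i''\ge-2\sigma^2$ for all $i$. For the variances this is Lemma \ref{lem:traces}. For $F_i=(D+\kappa)^2/4n$, the same lemma and $j\le n$ give
$$
\tr_\Pi F_i''\ge\frac{D+\kappa}{2n}\,\tr_\Pi D''\ge-2\cdot\frac{D+\kappa}{2\sqrt n}\cdot S\ge-2\sigma^2 .
$$
Now $\Sigma$ is a convex function of $(F_1,\dots,F_J)$, and its partial derivatives are non-negative with sum $1$. Therefore $\tr_\Pi\Sigma''\ge-2\sigma^2\ge-2\Sigma$.
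\end{proof}

\subsection{From Hessians to homology}

We use the following facts from Wasserman's equivariant Morse theory \cite[\S4]{Was69}, for a finite group $G$ acting smoothly on a manifold. A smooth invariant function can be $C^2$-approximated by invariant functions whose critical points are non-degenerate. If such a function is proper and bounded below, then crossing the level of a critical point $x$ of index $i$ changes the sublevel set, up to equivariant homotopy equivalence, by attaching $G\times_{G_x}B^i$. Here the stabilizer $G_x$ acts linearly on the $i$-dimensional ball $B^i$.

In the quotient one attaches the polyhedron $B^i/G_x$, which has dimension $i$. So if all indices are less than $j$, the quotient of the manifold has no homology in degree $j$.

\begin{lemma}\label{lem:vanish}
Let $1\le j\le n$, and let $c$ be a regular value of $E-\frac j2\log\Sigma$. Then the open set
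$$
\Omega:=\Big\{p\in\cP^\circ\ \Big|\ E(p)-\frac j2\log\Sigma(p)>c\Big\}
$$
satisfies $H_j(\Omega/G)=0$.
\end{lemma}

\begin{proof}
Put $u:=E-\frac j2\log\Sigma-c$. Since $\Sigma$ is bounded below by a positive number, $\{u\ge0\}$ is a compact subset of $\cP^\circ$. For $0<\delta\le1$, the invariant function
$$
\Phi:=-E-\delta\log u
$$
is proper and bounded below on $\Omega=\{u>0\}$. Its critical points are the points where
\begin{equation}\label{eq:crit}
dE=-\lambda\,du,\qquad\lambda:=\delta/u .
\end{equation}

We first bound $\lambda$ at these points. As $0$ is a regular value of $u$, there is $u_0>0$ such that $|du|$ has a positive lower bound on $\{0\le u\le u_0\}$. On this set $\lambda=|dE|/|du|$ is bounded, and elsewhere $\lambda\le1/u_0$. So $\lambda\le\Lambda$ at all critical points, with $\Lambda$ independent of $\delta$. In particular the critical set is compact.

Next we compute the Hessian. We have
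$$
\Phi''=-E''-\lambda u''+\frac{\lambda^2}{\delta}\,du^2,\qquad
u''=E''-\frac j{2\Sigma}\,\Sigma''+\frac j2\,(d\log\Sigma)^2 .
$$
At a critical point, \eqref{eq:crit} gives $\frac j2\,d\log\Sigma=dE-du=-(1+\lambda)\,du$. Hence
$$
\Phi''=-(1+\lambda)E''+\frac{\lambda j}{2\Sigma}\,\Sigma''+\Big(\frac{\lambda^2}\delta-\frac2j\,\lambda(1+\lambda)^2\Big)du^2 .
$$
Let $\Pi$ be a tangent subspace of dimension $j$. By Lemma \ref{lem:smooth}, the first two terms have total trace at least $(1+\lambda)j-\lambda j=j$ on $\Pi$. With $B:=2(1+\Lambda)^2$, the coefficient of $du^2$ is at least $\lambda^2/\delta-B\lambda\ge-B^2\delta/4$. Since $|du|$ is bounded on $\Omega$, we can fix $\delta$ so small that
$$
\tr_\Pi\Phi''\ge j/2
$$
for every such $\Pi$ at every critical point.

Finally, perturb $\Phi$ on a compact neighborhood of its critical set to an invariant function with non-degenerate critical points. If the perturbation is $C^2$-small, the new critical points are close to the old ones, and their Hessians still have positive trace on every subspace of dimension $j$. All their indices are therefore less than $j$.
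\end{proof}

\subsection{From homology to entropy growth}

The next statement is the main tool of the paper.

\begin{proposition}\label{prop:growth}
Let $1\le j\le n$, $0<s\le s'$ and $h\in\R$, and put
$$
h':=h+j\log(s'/s).
$$
For every $z\in H_j(\cQ(s,h)/G)$ there is a class $z'\in H_j(\cQ(s',h')/G)$ which has the same image as $z$ in $H_j(\cQ(s')/G)$.
\end{proposition}

\begin{proof}
The class $z$ is carried by $A/G$ for some compact invariant set $A\subset\cQ(s,h)$. Moving $A$ slightly towards the barycenter of the simplex, we may assume that $A\subset\cP^\circ$. Choose $\eps$ so small that $\Sigma<s^2$ and $E>h$ on $A$. By compactness and Sard's theorem, $E-\frac j2\log\Sigma$ has a regular value
$$
c>h-j\log s=h'-j\log s'
$$
such that $A$ lies in the set $\Omega$ of Lemma \ref{lem:vanish}. Consider the invariant open sets
$$
U:=\Omega\cap\{\Sigma<s'^2\},\qquad W:=\Omega\cap\Big\{c+\frac j2\log\Sigma>h'\Big\}.
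$$
They cover $\Omega$, because $c+j\log s'>h'$. By \eqref{eq:approx} and the definition of $\Omega$,
$$
A\subset U\subset\cQ(s'),\qquad U\cap W\subset\cQ(s',h').
$$
The Mayer--Vietoris sequence and Lemma \ref{lem:vanish} give an exact sequence
$$
H_j\big((U\cap W)/G\big)\longrightarrow H_j(U/G)\oplus H_j(W/G)\longrightarrow H_j(\Omega/G)=0 .
$$
So the class in $H_j(U/G)$ that represents $z$ comes from $(U\cap W)/G$.
\end{proof}

\subsection{Small Gaussian measures}

The following lemma provides the cycle from which we start. We take $\kappa=0$. Let $\hat M$ be a closed Riemannian manifold of dimension $n$, possibly disconnected, on which $G$ acts freely by isometries. Let $d$ be the minimum of the Riemannian distance and some positive constant.

\begin{lemma}\label{lem:gauss}
For every $\eps>0$ there are a number $s\in(0,\eps)$, an invariant finite set $Y\subset\hat M$ with invariant weights of total $v(Y)=\vol(\hat M)$, and a continuous equivariant map
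$$
\mu:\hat M\to\cQ\big(s,\ n\log(\sqrt{2\pi e}\,s)-\eps\big)\subset\cP(Y)
$$
such that $\mu(x)$ is supported in the open $\eps$-ball around $x$ for all $x$.
\end{lemma}

\begin{proof}
The standard Gaussian measure on $\R^n$ has entropy $n\log\sqrt{2\pi e}$. Two independent samples are at mean distance at most $\sqrt{2n}$. By the Gaussian Poincar\'e inequality, every $1$-Lipschitz function has variance at most $1$. These three facts remain true, up to an arbitrarily small error, for the Gaussian conditioned to a large ball.

Place this conditioned measure in $T_x\hat M$, and let $\nu_x$ be its image under $w\mapsto\exp_x(rw)$. As $r\to0$, this map is injective on the ball, with Lipschitz constant $r(1+o(1))$ and Jacobian $r^n(1+o(1))$, uniformly in $x$. Given $\theta>0$, we can therefore arrange the following for all small $r$ and all $x$:
\begin{itemize}
\item the entropy of $\nu_x$ relative to the volume is at least $n\log(\sqrt{2\pi e}\,r)-\theta$;
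\item every $1$-Lipschitz function has standard deviation at most $(1+\theta)r$ for $\nu_x$;
\item the mean distance between two samples of $\nu_x$ is at most $(1+\theta)\sqrt{2n}\,r$.
\end{itemize}
The family $\nu_x$ is equivariant, and continuous in total variation.

Lift a fine partition of $\hat M/G$ to an invariant partition of $\hat M$ into finitely many Borel sets $C_y$, of positive volume and of diameter at most $\theta r$. Choose points $y\in C_y$ equivariantly, and put $v_y:=\vol(C_y)$ and $\mu(x)_y:=\nu_x(C_y)$. By Jensen's inequality, $\Ent(\mu(x))$ is at least the entropy of $\nu_x$. Every $1$-Lipschitz function on $Y$ extends to one on $\hat M$, and mass has moved by at most $\theta r$. Hence
$$
S(\mu(x))\le(1+2\theta)r,\qquad D(\mu(x))\le(1+\theta)\sqrt{2n}\,r+2\theta r .
$$
It follows that $\sigma(\mu(x))<s:=(1+3\theta)r$. It remains to take $\theta$, and then $r$, small enough.
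\end{proof}

\section{Minimal length product over $\Z_2$-homology bases for manifolds}\label{sec:manifolds}

In this section, homology and cohomology have coefficients in $\Z_2$.

\subsection{From entropy growth to length product}

Let $X$ be a compact polyhedron, and let $\alpha_1,\dots,\alpha_n\in H^1(X)$ have non-zero cup product. These classes define a principal covering $\hat X\to X$ with group $G=\Z_2^n$, which may be disconnected. For $t\ge0$ put
$$
\eta(t):=\max\Big\{-x\log x-(1-x)\log(1-x)\ \Big|\ 0\le x\le\frac1{1+t^2}\Big\}.
$$
Thus $\eta(0)=\log2$, and $\eta(t)\to0$ as $t\to\infty$.

\begin{proposition}\label{prop:product}
Let $G=\Z_2^n$ act on a weighted space $Y$, and let $0<L_1\le\dots\le L_n$ be such that $d(y,gy)\ge L_k$ whenever the $k$-th coordinate of $g$ is non-zero. Fix $t\ge0$ and put
$$
s_k:=\frac{L_k+2\kappa}{4\sqrt n+2t}\qquad(1\le k\le n).
$$
If there is a continuous equivariant map $\mu:\hat X\to\cQ(s_0,h_0)$ with $0<s_0\le s_1$, then
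$$
\log\frac{v(Y)}{2^n}\ge h_0+\sum_{k=1}^n\log\frac{s_k}{s_0}-n\,\eta(t).
$$
\end{proposition}

\begin{proof}
For $1\le k\le n+1$, let $Y_k$ be the quotient of $Y$ by the first $k-1$ factors of $G$. We give it the quotient metric, and give each point the weight of any one of its preimages. The product $G_k$ of the remaining factors acts on $Y_k$, and $v(Y_{n+1})=2^{-n}v(Y)$. We write $\cQ_k$ for the sets $\cQ$ in $\cP(Y_k)$.

Let $k\le n$ and $p\in\cQ_k(s_k)$. The function $\varphi_p(y):=\sum_zp_z\,d(y,z)$ on $Y_k$ is $1$-Lipschitz. Its mean for $p$ is
\begin{equation}\label{eq:mean}
D(p)<2\sqrt n\,s_k-\kappa=L_k/2-ts_k ,
\end{equation}
and the triangle inequality gives
\begin{equation}\label{eq:sep}
\varphi_p(y)+\varphi_p(gy)\ge d(y,gy)\ge L_k\qquad\text{for all non-zero }g\in G_k .
\end{equation}
We draw two consequences.

\smallskip

First, \emph{$G_k$ acts freely on $\cQ_k(s_k)$}. Indeed, if a non-zero element fixed $p$, it would preserve $\varphi_p$. Then \eqref{eq:sep} would give $\varphi_p\ge L_k/2$ everywhere, contradicting \eqref{eq:mean}. The coordinates of $G_k$ therefore define classes
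$$
\beta_k,\dots,\beta_n\in H^1(\cQ_k(s_k)/G_k).
$$
We use the same names for their restrictions to subsets.

\smallskip

Second, \emph{the push-forward $\bar p$ of $p$ to $Y_{k+1}$ satisfies}
\begin{equation}\label{eq:push}
\sigma(\bar p)\le\sigma(p),\qquad\Ent(\bar p)\ge\Ent(p)-\eta(t).
\end{equation}
The first inequality holds because the projection $Y_k\to Y_{k+1}$ is $1$-Lipschitz. For the second, note that by \eqref{eq:sep} the set $\{\varphi_p<L_k/2\}$ contains at most one of the two points in each fiber. Enlarge it to a set $A$ which contains exactly one. The variance of $\varphi_p$ is less than $s_k^2$, so \eqref{eq:mean} and the one-sided Chebyshev inequality give
$$
p(Y_k\setminus A)\le\frac1{1+t^2}.
$$
A point of $Y_k$ is determined by its projection and by whether it lies in $A$. So $\Ent(p)-\Ent(\bar p)$ is the conditional Shannon entropy of the indicator of $A$, given the projection. It is at most the entropy of this indicator, which is at most $\eta(t)$. This proves \eqref{eq:push}.

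The push-forward is equivariant with respect to $G_k\to G_{k+1}$. For $i>k$, it therefore pulls the class $\beta_i$ back to the class of the same name.

\smallskip

Define $h_k:=h_{k-1}+(n-k+1)\log(s_k/s_{k-1})-\eta(t)$. For $1\le k\le n+1$ we construct
$$
z_k\in H_{n-k+1}\big(\cQ_k(s_{k-1},h_{k-1})/G_k\big)\qquad\text{with}\qquad\langle\beta_k\cup\dots\cup\beta_n,z_k\rangle=1,
$$
where the empty cup product is the unit. The map induced by $\mu$ on $X$ pulls $\beta_i$ back to $\alpha_i$. So for $z_1$ we take the image of a class in $H_n(X)$ on which $\alpha_1\cup\dots\cup\alpha_n$ does not vanish.

Suppose that $z_k$ is given, with $k\le n$. Proposition \ref{prop:growth}, with $j=n-k+1$, provides a class
$$
z_k'\in H_{n-k+1}\big(\cQ_k(s_k,h_k+\eta(t))/G_k\big)
$$
that is homologous to $z_k$ in $\cQ_k(s_k)/G_k$. All of $\beta_k,\dots,\beta_n$ are defined on this last space, so their product takes the value $1$ on $z_k'$. By \eqref{eq:push}, the push-forward of $\beta_k\cap z_k'$ is a suitable class $z_{k+1}$.

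Since $z_{n+1}\neq0$, the set $\cQ_{n+1}(s_n,h_n)$ is not empty. By \eqref{eq:jensen}, $h_n<\log v(Y_{n+1})$. Summing the definitions of the $h_k$ gives $h_n=h_0+\sum_k\log(s_k/s_0)-n\eta(t)$.
\end{proof}

We can now define the constants of the introduction:
$$
c_n:=\inf_{t\ge0}\Big(4+\frac{2t}{\sqrt n}\Big)e^{\eta(t)} .
$$
Clearly $c_n\ge4$. The choice $t=0$ gives $c_n\le8$, and $t=n^{1/4}$ shows that $c_n\to4$. We will also use the inequality
\begin{equation}\label{eq:ball}
b_n=\frac{\pi^{n/2}}{\Gamma(1+n/2)}\le\Big(\frac{2\pi e}n\Big)^{n/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:cup}]
Order the classes so that the numbers $L_k:=L(\alpha_k)$ are non-decreasing. Give the covering $\hat M$ the lifted metric, and let $d$ be the minimum of its distance and $L_n$. A path from $x$ to $gx$ projects to a loop on which $\alpha_k$ takes the value $g_k$. Hence $d(x,gx)\ge L_k$ when $g_k\neq0$.

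Fix $t\ge0$ and take $\kappa=0$. For small $\eps$, Lemma \ref{lem:gauss} provides the data of Proposition \ref{prop:product}, with $v(Y)=2^n\vol(M)$ and $h_0=n\log(\sqrt{2\pi e}\,s_0)-\eps$. The terms in $s_0$ cancel. Letting $\eps\to0$, we obtain
$$
\vol(M)\ge e^{-n\eta(t)}\prod_{k=1}^n\frac{\sqrt{2\pi e}\,L_k}{4\sqrt n+2t}.
$$
The inequality follows from \eqref{eq:ball} and the definition of $c_n$.

For the last assertion, take the round $\R P^n$ of curvature $1$, with every $\alpha_k$ equal to the generator. Then $L(\alpha_k)=\pi$, and the volume is $(n+1)b_{n+1}/2\le(n+1)b_n$. So any admissible constant is at least $\pi(n+1)^{-1/n}$.
\end{proof}

\subsection{From cup products to homology bases}

We pass to bases as in \cite{BK16,BKP}. Let $b$ be the dimension of $H_1(M)$. Choose loops $\gamma_1,\dots,\gamma_b$ one after another, each as short as possible among those whose class is independent of the previous ones. They are closed geodesics. Let $\alpha_1,\dots,\alpha_b$ be the dual basis of $H^1(M)$. A loop shorter than $\gamma_k$ has its class in the span of $[\gamma_1],\dots,[\gamma_{k-1}]$, where $\alpha_k$ vanishes. Therefore
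\begin{equation}\label{eq:dual}
L(\alpha_k)=\ell(\gamma_k).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:tori}]
The cohomology of $T$ is the exterior algebra on $H^1(T)$, so $\alpha_1\cup\dots\cup\alpha_n\neq0$. Apply Theorem \ref{th:cup} and \eqref{eq:dual}. The integral classes of the $\gamma_k$ have odd determinant, so they also form a real basis.
\end{proof}

For the lower bound stated in the introduction, the Minkowski--Hlawka theorem \cite{Cas} gives a lattice of covolume $1$ with no non-zero vector in the open ball of volume $1$ around the origin. On the corresponding flat torus, every homology basis has length product at least $1/b_n$.

\begin{proof}[Proof of Corollary \ref{cor:det}]
By \cite[Section 2.2]{BKP}, the invariant $\Det_2$ is \emph{balanced}. This means that there are positive integers $q,m$ with $qn=mb$ such that, in any basis, $\Det_2F_M$ is a sum of products of $q$ coefficients $F_M(\alpha_{i_1},\dots,\alpha_{i_n})$, and each index occurs exactly $m$ times in each product. One of these products is non-zero. Apply Theorem \ref{th:cup} to its $q$ factors and multiply. With \eqref{eq:dual}, this gives
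$$
\Big(\prod_{k=1}^b\ell(\gamma_k)\Big)^m\le\Big(\frac{c_n^{\,n}}{b_n}\vol(M)\Big)^q .
$$
Now take $m$-th roots.
\end{proof}

\subsection{Minimal length product for Finsler tori}

The \emph{volume ratio} of a norm on $\R^n$ with unit ball $K$ is $(\vol K/\vol\mathcal E)^{1/n}$, where $\mathcal E$ is the ellipsoid of largest volume contained in $K$. By a theorem of Ball \cite{Bal91}, it is at most $2\,b_n^{-1/n}$. It is bounded independently of $n$ for many families of norms, such as the $\ell^p$ norms with $1\le p\le2$.

\begin{corollary}\label{cor:finsler}
Let $T$ be a reversible Finsler $n$-torus of Busemann--Hausdorff volume $V$, whose tangent norms have volume ratio at most $w$. Then some closed geodesics $\gamma_1,\dots,\gamma_n$ form a $\Z_2$-homology basis and satisfy
$$
\prod_{k=1}^n\ell(\gamma_k)\le\frac{(c_nw)^n}{b_n}\cdot V .
$$
\end{corollary}

\begin{proof}
The ellipsoids $\mathcal E$ are the unit balls of a continuous Riemannian metric. This metric dominates the Finsler metric and has volume at most $w^nV$. Approximate it from above by smooth metrics, and apply Theorem \ref{th:tori} to them. The $k$-th loop of a basis chosen as above for the Finsler metric is no longer than the $k$-th loop for any larger metric.
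\end{proof}

\section{Product inequalities in higher degree and for complexes}\label{sec:beyond}

\subsection{Product of radii over a factorization of the top class}

No covering is needed here. We take $G$ trivial and $\kappa=0$.

\begin{proof}[Proof of Theorem \ref{th:radii}]
Choose numbers $0<r_i<\rho(\alpha_i)$, and reorder the classes so that $r_1\le\dots\le r_m$. Put $s_i:=r_i/(2\sqrt n)$. Apply Lemma \ref{lem:gauss} to $M$ with its Riemannian distance and with $\eps<s_1$. We get a weighted space $Y\subset M$ and a map
$$
\mu:M\to\cQ(s_0,h_0),\qquad h_0=n\log(\sqrt{2\pi e}\,s_0)-\eps,\qquad s_0<s_1 .
$$

Consider the affine map $a:\cP(Y)\to L^\infty(M)$ given by $a(p)=\sum_yp_y\,\iota(y)$. For $z\in Y$,
$$
\|a(p)-\iota(z)\|_\infty\le\sum_yp_y\,d(y,z).
$$
The mean of the right-hand side over $z$, with respect to $p$, is $D(p)$. So $a(p)$ lies within $D(p)$ of $\iota(M)$, and $a$ maps $\cQ(s_i)$ into $U_{r_i}$. Extend $\alpha_i$ to $U_{r_i}$, and let $\beta_i\in H^{d_i}(\cQ(s_i))$ be the pull-back of the extension. The map $a\circ\mu$ is $\eps$-close to $\iota$, so the two are homotopic in $U_{r_1}$. It follows that $\mu^*\beta_i=\alpha_i$.

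Put $n_i:=d_i+\dots+d_m$, with $n_{m+1}=0$, and $h_i:=h_{i-1}+n_i\log(s_i/s_{i-1})$. We construct classes
$$
z_i\in H_{n_i}\big(\cQ(s_{i-1},h_{i-1})\big)\qquad\text{with}\qquad\langle\beta_i\cup\dots\cup\beta_m,z_i\rangle\neq0 .
$$
Start with $z_1:=\mu_*[M]$. Given $z_i$, Proposition \ref{prop:growth} with $j=n_i$ gives a class $z_i'$ in $\cQ(s_i,h_i)$ that is homologous to $z_i$ in $\cQ(s_i)$. The classes $\beta_i,\dots,\beta_m$ are all defined on $\cQ(s_i)$, so we can take $z_{i+1}:=\beta_i\cap z_i'$.

In the end $z_{m+1}\neq0$, and so $\cQ(s_m,h_m)$ is not empty. By \eqref{eq:jensen},
$$
\log\vol(M)>h_m=h_0+\sum_{i=1}^md_i\log\frac{s_i}{s_0}=\sum_{i=1}^md_i\log\Big(\sqrt{\frac{2\pi e}n}\cdot\frac{r_i}2\Big)-\eps .
$$
Let $\eps\to0$ and $r_i\to\rho(\alpha_i)$, and use \eqref{eq:ball}.
\end{proof}

The unit sphere has filling radius $\frac12\arccos(-\frac1{n+1})>\pi/4$ by \cite{Kat83}, and volume at most $2(n+1)b_n$. This justifies the remark that follows Theorem \ref{th:radii}.

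\begin{proof}[Proof of Corollary \ref{cor:groups}]
It is enough to show that $\rho(\alpha_i)\ge r:=\ell(\gamma_i)/6$. This is Gromov's argument \cite[1.2.B]{Gro83}, which we recall.

The principal $\Gamma_i$-covering of $M$ has trivial holonomy along loops shorter than $6r$. Trivialize it over each open $r$-ball of $M$ by transport along short paths from the center. Cover $U_r$ by the open $r$-balls of $L^\infty(M)$ centered on $M$. If the balls centered at $x$ and $x'$ meet, then $d(x,x')<2r$, and we take the transport along a shortest path from $x$ to $x'$ as transition function. When three balls meet, their centers form a triangle of perimeter less than $6r$, so the cocycle condition holds. We obtain a principal $\Gamma_i$-covering of $U_r$ which extends the given one. Therefore $\alpha_i$ extends to $U_r$.
\end{proof}

\subsection{Minimal length product for simplicial complexes}\label{sec:complex}

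We return to $\Z_2$-coefficients and take $\kappa:=\sqrt n-1$. Let $\hat X$ be a finite regular covering of $X$, and let $Y$ be its set of vertices. We give $Y$ unit weights and the edge-path metric, possibly truncated at a constant larger than $1$. Barycentric coordinates define an equivariant map $\mu:\hat X\to\cP(Y)$.

Each measure $\mu(x)$ is supported on a set of diameter at most $1$. So it satisfies $S\le1/2$, $D\le1$ and $\Ent\ge0$. By the choice of $\kappa$,
\begin{equation}\label{eq:start}
\mu(\hat X)\subset\cQ(s_0,h_0)\qquad\text{for all }s_0>1/2\text{ and }h_0<0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:complex}]
Order the numbers $L_k:=L(\alpha_k)$ increasingly. Each is at least $3$. Take the covering with group $\Z_2^n$ defined by the classes, with the metric truncated at $L_n$. We apply Proposition \ref{prop:product} with $t=0$. Then $v(Y)=2^nN$ and
$$
s_k=\frac{L_k+2\sqrt n-2}{4\sqrt n}>\frac12 .
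$$
Letting $s_0\to1/2$ and $h_0\to0$ in \eqref{eq:start}, we get
$$
N\ge2^{-n}\prod_{k=1}^n2s_k\ge\prod_{k=1}^n\frac{L_k}{4\sqrt n}.\qedhere
$$
\end{proof}

Theorem \ref{th:complex} says nothing when all the lengths are small, but Proposition \ref{prop:growth} still does.

\begin{corollary}\label{cor:vertices}
Under the hypotheses of Theorem \ref{th:complex}, $N\ge\frac14e^{\sqrt n/3}$. This holds in particular for every triangulation of $\R P^n$ or of the $n$-torus.
\end{corollary}

The classical lower bound for these triangulations is quadratic in $n$ \cite{AM91}, while $\R P^n$ can be triangulated with $e^{O(\sqrt n\log n)}$ vertices \cite{AAK22}. This is an active subject, and we claim no priority for the corollary. We record it because it follows from the method in a few lines.

\begin{proof}
Let $\hat X$ be a connected component of the covering above, with deck group $G\subset\Z_2^n$ and with the untruncated metric. Non-zero elements of $G$ move every vertex by at least $3$. Put $s':=\frac12\big(1+\frac1{2\sqrt n}\big)$, so that $D<3/2$ on $\cQ(s')$.

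As in Proposition \ref{prop:product}, $G$ acts freely on $\cQ(s')$. Its coordinates define classes on $\cQ(s')/G$ which pull back to the $\alpha_k$. Hence $\mu$ induces a non-zero map from $H_n(X)$ to $H_n(\cQ(s')/G)$. By Proposition \ref{prop:growth} and \eqref{eq:start}, the set $\cQ(s')$ contains measures whose entropy exceeds any given number less than
$$
n\log(2s')\ge\frac{\sqrt n}2-\frac18 .
$$

On the other hand, let $p\in\cQ(s')$. Since $D(p)<3/2$, some vertex $z$ satisfies $\sum_yp_y\,d(y,z)<3/2$. At most $N^r$ vertices lie at distance $r$ from $z$. Jensen's inequality gives
$$
\Ent(p)\le\log(2N)\sum_yp_y\,d(y,z)+\log\sum_y(2N)^{-d(y,z)}\le\frac32\log(2N)+\log2 .
$$
Comparing the two bounds gives $\log N\ge\sqrt n/3-\frac53\log2-\frac1{12}\ge\sqrt n/3-\log4$.
\end{proof}

\end{document}
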